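\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cptwo}{\C\mathbb{P}^2}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ct}{\widetilde{C}}
\DeclareMathOperator{\Bk}{Bk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{The number of cusps of a symplectic plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complex rational cuspidal plane curve has at most four cusps, and in higher genus the number of cusps is bounded linearly in the genus. These results rest on the logarithmic Bogomolov--Miyaoka--Yau inequality, which is not available for symplectic curves. We prove that the number of cusps of a symplectic cuspidal curve in $\cptwo$ is nonetheless bounded by a linear function of its genus, independently of the degree and of the types of the cusps. In particular, there is a universal bound for symplectic rational cuspidal curves, and cuspidal contact manifolds with many cusps have no rational homology ball fillings. The proof combines averaged signatures of branched covers, a Zariski decomposition for pseudoholomorphic curves, and the knot invariant $\Upsilon$.
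\end{abstract}

\maketitle

\section{Introduction}

In~\cite{bigGS,GSfill}, Golla and Starkston began the study of \emph{symplectic cuspidal curves}. These are irreducible singular symplectic surfaces whose singularities, called cusps, are modeled on locally irreducible germs of complex curves. Such a curve is \emph{rational} if its geometric genus is zero. The guiding question is how much of the rigidity of complex cuspidal curves in $\cptwo$ survives in the symplectic category. Symplectic rational cuspidal curves are isotopic to complex ones in degrees up to $7$, and also when they have a single cusp whose link is a torus knot~\cite{bigGS,GKutle}. On the other hand, there are symplectic curves with nodes and cusps that are not isotopic to any complex curve~\cite{Moishezon}.

A basic form of rigidity of complex curves is that the topology of the curve controls the number of its singular points, whatever the degree. This was conjectured by Zaidenberg. After work of Orevkov and Zaidenberg~\cite{OZ}, Tono proved that a complex cuspidal curve of genus $g$ has at most $(21g+17)/2$ cusps~\cite{Tono} (see~\cite{Orevkov} for an extension). In the rational case the bound was lowered to six by Palka~\cite{Palka}, and to the optimal value four by Koras and Palka~\cite{KorasPalka}. All of these arguments use the logarithmic Bogomolov--Miyaoka--Yau inequality, for which no symplectic proof is known. To our knowledge, every bound previously available for symplectic curves grows with the degree, and it was not known whether a symplectic rational cuspidal curve can have arbitrarily many cusps. We show that it cannot, and that Tono's theorem holds symplectically, with different constants.

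\begin{theorem}\label{thm:main}
There is a constant $\kappa$ such that every symplectic cuspidal curve in $\cptwo$ of geometric genus $g$ has at most $200g+\kappa$ cusps. In particular, a symplectic rational cuspidal curve in $\cptwo$ has at most $\kappa$ cusps.
\end{theorem}

Linear growth in $g$ is optimal, already for complex curves~\cite{Hirano}. The constant is effective, but we have not tried to optimize it: the proof gives $\kappa=10^{18}$. In particular, we do not decide whether four is the right bound for rational curves.

Nodes can be smoothed symplectically, so the theorem also applies to irreducible curves with cusps and $\delta$ nodes, with $g+\delta$ in place of $g$. Pseudoholomorphic curves can be perturbed to singular symplectic curves with the same singularity types~\cite[Section~2]{bigGS}. Hence, for every tame almost complex structure $J$ on $\cptwo$, an injective $J$-holomorphic sphere has at most $\kappa$ critical points.

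Next we turn to fillings. The concave neighborhood of a rational cuspidal curve $C$ of positive self-intersection determines a contact manifold $(Y_C,\xi_C)$. By~\cite[Theorem~1.3]{GSfill}, it is not fillable if the self-intersection is large. We obtain an obstruction that depends only on the number of cusps.

\begin{cor}\label{cor:fill}
If $C$ is a rational cuspidal curve of positive self-intersection with more than $\kappa$ cusps, then $(Y_C,\xi_C)$ has no strong symplectic filling that is a rational homology ball.
\end{cor}

The proof of Theorem~\ref{thm:main} has two parts. The first is a substitute for the Bogomolov--Miyaoka--Yau inequality. The complement of $C$ has finite first homology, but removing one more sphere produces a circle of characters. Averaging the twisted signatures over this circle gives the following bound, in which the degree does not appear.

\begin{theorem}\label{thm:sphere}
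Let $C\subset\cptwo$ be a symplectic cuspidal curve of genus $g$, and let $D$ be its total transform in the minimal resolution. Suppose that an embedded symplectic sphere of self-intersection $-1$ or $0$ meets $D$ transversely and positively, in $n$ smooth points of $D$. Then $C$ has at most $72g+86n+2$ cusps.
\end{theorem}

The second part is to find a sphere that meets $D$ in few points. We look for it in the negative part of a Zariski decomposition of $K+\Theta$, where $\Theta$ is supported on $D$ and has small coefficients. Knot Floer homology guarantees that this class is negative enough. The main difficulty comes from cusps whose last exceptional curve is highly tangent to the proper transform, since the characters may be trivial around that curve. We show by a rank argument that there are few such cusps, and we use a sharper form of Theorem~\ref{thm:sphere} that tolerates them.

Several ingredients have precedents. Signatures of branched covers were applied to symplectic curves in~\cite{RubermanStarkston,GKutle}. Borodzik used integrals of Tristram--Levine signatures to bound the $M$-numbers of plane curve singularities~\cite{Borodzik}, and cyclic covers of large prime order appear in~\cite{Urzua}. The Floer-theoretic input is a variant of the obstruction of Borodzik and Livingston~\cite{BL}. The peeling argument in Section~\ref{s:test} follows the algebraic theory~\cite{Wakabayashi,Fujita,OZ,Tono}. Minimal models with fractional boundary were applied to cuspidal curves by Palka~\cite{Palka}, and symplectic versions of parts of this theory were developed in~\cite{Zhang,LiNing}.

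\subsubsection*{Organization}
In Section~\ref{s:background} we set the notation and bound the self-intersection of the proper transform. In Section~\ref{s:signature} we prove the averaged signature inequality. We apply it to cuspidal curves in Section~\ref{s:test}, proving Theorem~\ref{thm:sphere}. Section~\ref{s:finding} constructs spheres to which these results can be applied. In Section~\ref{s:proof} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:fill}. Section~\ref{s:questions} contains some questions.

\section{Background on symplectic cuspidal curves}\label{s:background}

We refer to~\cite[Sections~2 and~3]{bigGS} for singular symplectic curves and their blow-ups. We identify homology and cohomology by Poincar\'e duality, and curves with their classes. We write $K$ for the canonical class of the manifold at hand.

\subsection{Resolutions}
Throughout, $C\subset\cptwo$ is a symplectic cuspidal curve of degree $d$ and geometric genus $g$, with $c\ge1$ cusps. Let $X$ be the minimal resolution, obtained by $N\ge c$ blow-ups, and let $h,e_1,\dots,e_N$ be the standard basis of $H_2(X)$. The proper transform $\Ct$ is smooth, and $\Ct\cdot e_j\ge2$ for every $j$. Let $Q$ be the exceptional divisor and $D=\Ct\cup Q$. The components $D_v$ of $D$ form a basis of $H_2(X;\Q)$, and $Q$ is a negative definite forest of spheres.

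Let $E_i$ be the last exceptional curve over the $i^{\rm th}$ cusp, and let $\ell_i=\Ct\cdot E_i$ be the last entry of its multiplicity sequence. We number the cusps so that
\[
\ell_1\ge\ell_2\ge\dots\ge\ell_c\ge2 .
\]
The curve $\Ct$ is tangent to $E_i$ at one point, and it meets at most one other exceptional curve over the same cusp, transversely and at the same point. We have $K\cdot E_i=-1$, while $K\cdot D_v\ge0$ for the other components of $Q$. Each blow-up creates a curve of $K$-degree $-1$ and raises the $K$-degree of at most two others by one. Therefore
\begin{equation}\label{e:KQ}
\sum_{D_v\subset Q}\max(K\cdot D_v,0)\le N .
\end{equation}

Blowing up $\ell_i$ more times at $\Ct\cap E_i$, for each $i$, gives the normal crossing resolution $\widehat X$. The total transform $\widehat D$ is a tree, and we write $\widehat C$ for the proper transform of $C$. The new curves over the $i^{\rm th}$ cusp form a chain of $\ell_i-1$ spheres of square $-2$, followed by a sphere $V_i$ of square $-1$. Only the two ends of this chain meet other components. The sphere $V_i$ meets $\widehat C$ and exactly two exceptional curves, and all other exceptional curves over the cusp have square at most $-2$.

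\subsection{Pseudoholomorphic curves}
Let $M$ be a simply connected closed symplectic $4$-manifold with $b_2^+=1$, and let $J$ be a tame almost complex structure. A \emph{curve} is an irreducible $J$-holomorphic curve. A class in $H_2(M;\R)$ is \emph{effective} if it is a non-negative combination of curves, and \emph{nef} if it pairs non-negatively with all curves. Distinct curves intersect non-negatively. Every curve satisfies $\Gamma^2+K\cdot\Gamma\ge-2$, with equality only for embedded spheres. We will use the following consequence of Taubes' theorem and the wall-crossing formula.

\begin{theorem}[\cite{Taubes,LiLiu}]\label{thm:SW}
If $y\in H_2(M;\Z)$ and $y^2-K\cdot y\ge0$, then one of $y$ and $K-y$ is represented by a (possibly empty) $J$-holomorphic cycle through any given $\frac12(y^2-K\cdot y)$ points.
\end{theorem}

Let $\Pc$ be the component of $\{y^2>0\}$ containing the symplectic class. By Theorem~\ref{thm:SW} and convexity, all classes in $\Pc$ are effective, so nef classes lie in the closure of $\Pc$. We call a class \emph{big} if it is the sum of a class in $\Pc$ and an effective class. This is an open condition.

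We also need two standard facts, which are linear algebra and hold here as for algebraic surfaces. The first is the \emph{negativity lemma}. Suppose that a divisor is supported on curves with negative definite intersection matrix, and that it pairs non-positively with each of them. Then its coefficients are non-negative, and they are all positive if the divisor is non-zero and the configuration is connected. The second is the \emph{Zariski decomposition}~\cite{Bauer}. Every effective class $y$ can be written as $P+R$, where $P$ is nef and $R$ is an effective divisor whose components have negative definite intersection matrix and are orthogonal to $P$. The divisor $R$ is the smallest effective divisor for which $y-R$ is nef.

On $X$ we fix a tame $J$ that is generic among those for which $D$ is holomorphic. By the index formula, every curve of negative square that is not a component of $D$ is then an exceptional sphere. The class $h$ is nef, since $dh$ is a positive combination of all components of $D$ and pairs non-negatively with each of them.

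\begin{lemma}\label{l:fiber}
Suppose that $N\ge3$. Let $P\in H_2(X;\R)$ be nef, with $P^2=0$ and $K\cdot P<0$. Then $P$ is a positive multiple of the class of an embedded $J$-holomorphic sphere not contained in $D$.
\end{lemma}

\begin{proof}
Consider the bases $h',e_1',\dots,e_N'$ obtained from the standard one by permutations and Cremona reflections. These moves preserve $K$ and $\Pc$, and each $e_j'$ is an exceptional class, hence effective. For small $\varepsilon>0$ the class $P-\varepsilon K$ lies in $\Pc$, and $(P-\varepsilon K)\cdot h'=P\cdot h'+3\varepsilon$. Only finitely many $h'$ have bounded pairing with a class in $\Pc$, so we can choose the basis to minimize $P\cdot h'$. Write $P=ah'-\sum w_je_j'$ with $w_1\ge\dots\ge w_N\ge0$. Minimality gives $a\ge w_1+w_2+w_3$, and $K\cdot P<0$ gives $\sum w_j<3a$. If $w_3>0$, then
\begin{align*}
P^2&>a^2-w_1^2-w_2^2-w_3(3a-w_1-w_2)\\
&=(a-w_1-w_2-w_3)(a+w_1+w_2-2w_3)+2(w_1w_2-w_3^2)\ge0,
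\end{align*}
a contradiction. So $w_3=0$, and $a^2=w_1^2+w_2^2$ forces $w_2=0$. Thus $P=aF$, where $F=h'-e_1'$ is nef and primitive, and $K\cdot F=-2$.

The class $K-F$ is not effective, as it pairs negatively with $F$. Hence $F$ is represented by a cycle through any point. Choose a point that lies neither on $D$ nor on any of the countably many curves of negative square. The component through it has non-negative square and is orthogonal to $F$, so its class is a multiple of $F$. Comparing areas, its class is $F$, and it is an embedded sphere by adjunction.
\end{proof}

\subsection{The self-intersection of the proper transform}

\begin{lemma}\label{l:selfint}
We have $-N-4g\le\Ct^2\le2\ell_c+4g+5$. Consequently,
\[
-2\ell_c-2g-7\le K\cdot\Ct\le N+6g .
\]
\end{lemma}

\begin{proof}
For $g=0$, the upper bound follows from~\cite[Theorem~1.3]{GSfill}, which says that $\Ct^2\le2\ell_c+1$. For $g>0$ it follows from K\"utle's theorem~\cite{Kutle}: a symplectic surface of genus $g$ and square greater than $4g+5$ can only lie in a blow-up of a ruled surface over a base of genus $g$, whereas $X$ is simply connected.

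For the lower bound, let $L$ be the connected sum of the links of the cusps, and let $u_j=\Ct\cdot e_j$. The invariant $\Upsilon$ of~\cite{OSS} is additive under connected sums. The torus knot $T(u,u+1)$ has $\Upsilon(1)=-\lfloor u^2/4\rfloor$. By~\cite[Proposition~5.2.4]{BodnarNemethi}, the function $\Upsilon$ of an algebraic knot is the sum of those of the knots $T(u,u+1)$, as $u$ runs over its multiplicity sequence (see~\cite[Section~2]{FellerKrcatovich}). Hence $\Upsilon_L(1)=-\sum_j\lfloor u_j^2/4\rfloor$.

Remove from $\cptwo$ a regular neighborhood of an arc in $C$ through all the cusps, and a small ball centered at a smooth point of $C$. Then reverse the orientation. We obtain a genus-$g$ cobordism from the unknot to $L$, in a twice-punctured $\overline{\cptwo}$, whose class is $d$ times a generator. Zemke's inequality for cobordisms in negative definite manifolds~\cite[Theorem~1.1]{Zemke} reads, in this case,
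\[
\Upsilon_L(1)\ge\Upsilon_{T(d,d+1)}(1)-g .
\]
Therefore $\sum u_j^2-N\le d^2+4g$, which is the lower bound on $\Ct^2$. The last statement follows from $K\cdot\Ct=2g-2-\Ct^2$.
\end{proof}

\section{Signatures of balanced divisors}\label{s:signature}

Let $M$ be a simply connected closed symplectic $4$-manifold with $b_2^+=1$. A \emph{balanced divisor} in $M$ is a union $B$ of embedded symplectic surfaces $B_v$, meeting transversely and positively with no triple points, together with \emph{non-zero} integers $m_v$ such that
\[
\sum_v m_v[B_v]=0\in H_2(M;\Z).
\]
We also write $B$ for the class $\sum[B_v]$. The \emph{weight} of a double point in $B_u\cap B_v$ is the number $\gcd(m_u,m_v)^2/(m_um_v)$, which lies in $[-1,1]$. Let $w(B)$ be the sum of the weights of all double points, and define
\[
\Phi(B)=(K+B)^2+\chi(M\setminus B)+w(B).
\]
The adjunction formula and the identity $K^2=2\chi(M)+3\sigma(M)$ give
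\begin{equation}\label{e:logchern}
(K+B)^2=3\sigma(M)-\sum_vB_v^2+2\chi(M\setminus B).
\end{equation}
Let $g_v$ be the genus of $B_v$, and let $\Delta_B$ be the dual graph of $B$. Since $\sigma(M)+\chi(M)=4$, we get
\begin{equation}\label{e:Phi}
\Phi(B)=12+\sum_v\,(K\cdot B_v-1+4g_v)-3\chi(\Delta_B)+w(B).
\end{equation}

\begin{prop}\label{p:signature}
Let $B\subset M$ be a balanced divisor, and let $k$ be the dimension of the space of linear relations among the classes $[B_v]$. Suppose that $M\setminus B$ contains a negative definite plumbing of $z\ge0$ spheres along a forest. Then
\[
\Phi(B)\le6\big(\chi(M\setminus B)-z+k-1\big).
\]
Moreover, if $k=1$ then $\chi(M\setminus B)\ge0$.
\end{prop}

\begin{proof}
Let $U$ be the complement of an open regular neighborhood of $B$. The group $H_1(U)$ is generated by the meridians $\mu_v$ and has rank $k$, and $\mu_v\mapsto m_v$ defines a homomorphism to $\Z$. Fix a prime $p$ larger than all $|m_v|$ and than the order of the torsion of $H_1(U)$. For $0<j<p$, let $x_v\in(0,1)$ be the fractional part of $jm_v/p$, and let $\varphi$ be the character with $\varphi(\mu_v)=e^{2\pi ix_v}$. The $\varphi$-twisted signature of $U$ is
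\begin{equation}\label{e:Gsig}
\sigma_\varphi(U)=\sigma(M)-2\sum_vx_v(1-x_v)B_v^2+\sum_{B_u\cap B_v}(1-2x_u)(1-2x_v),
\end{equation}
where the last sum runs over the double points.

This is a standard consequence of the $G$-signature theorem (compare~\cite{Gilmer}), and we recall the derivation. Add two parallel copies of each $B_v$, in general position, and let $G$ be the first homology of the complement with $\Z/p$ coefficients. Any two meridians are independent in $G$, so the associated branched cover of $M$ is smooth. The $\varphi$-eigenspace of its cohomology has signature $\sigma_\varphi(U)$, and therefore
\[
\sigma_\varphi(U)-\sigma(M)=\frac1{|G|}\sum_{\gamma\ne1}\big(\overline\varphi(\gamma)-1\big)\,\sigma(\gamma),
\]
where $\sigma(\gamma)$ is the $\gamma$-signature. The preimage of $B_v$ has square $|G|B_v^2/p^2$, and each double point has $|G|/p^2$ preimages. With $\zeta=e^{2\pi i/p}$ and $0<a<p$, we have
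\[
\sum_{s=1}^{p-1}(\zeta^{-as}-1)\csc^2\frac{\pi s}p=-2a(p-a),\qquad\sum_{s=1}^{p-1}\zeta^{-as}\cot\frac{\pi s}p=-i(p-2a).
\]
Both sums vanish for $a=0$, so the parallel copies do not contribute, and \eqref{e:Gsig} follows.

Next we bound the twisted Betti numbers $b_i^\varphi$ of $U$. We have $b_0^\varphi=b_4^\varphi=0$. The twisted chain complex is defined over $\Z[\zeta]$, and modulo $1-\zeta$ it becomes the untwisted complex over $\Z/p$. Ranks can only drop under this reduction, so $b_1^\varphi\le\dim H_1(U;\Z/p)-1=k-1$. The character is non-trivial on every component of $\partial U$, so duality gives $b_3^\varphi\le b_1^\varphi$. Hence
\[
\chi(U)\le b_2^\varphi\le\chi(U)+2(k-1).
\]
For $k=1$ this shows that $\chi(U)=b_2^\varphi\ge0$. The components of the plumbing are simply connected, so they give a $z$-dimensional negative definite subspace for the twisted intersection form. Thus
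\begin{equation}\label{e:sigbound}
\sigma_\varphi(U)\le\chi(U)+2(k-1)-2z .
\end{equation}

Now average over $j$ and let $p\to\infty$. The averages are Riemann sums. Writing $\{\cdot\}$ for the fractional part, for non-zero integers $m$ and $m'$ we have
\[
\int_0^1\{mt\}(1-\{mt\})\,dt=\frac16,\qquad\int_0^1(1-2\{mt\})(1-2\{m't\})\,dt=\frac{\gcd(m,m')^2}{3mm'} ,
\]
the second being Franel's integral. So \eqref{e:Gsig} and \eqref{e:sigbound} give
\[
3\sigma(M)-\sum_vB_v^2+w(B)\le3\chi(U)+6(k-1)-6z .
\]
Adding $3\chi(U)$ to both sides and using \eqref{e:logchern} completes the proof.
\end{proof}

\section{Bounds from test spheres}\label{s:test}

A \emph{test sphere} is an embedded symplectic sphere in $X$, of square $-1$ or $0$, that meets $D$ transversely, positively, and only at smooth points of $D$. Every embedded $J$-holomorphic sphere of square $-1$ or $0$ that is not contained in $D$ becomes a test sphere after a small isotopy.

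Let $A=A_1\cup\dots\cup A_k$ be a union of $k\ge1$ disjoint test spheres. We view them also in $\widehat X$, and we expand each class $[A_j]$ in the basis of $H_2(\widehat X;\Q)$ given by the components of $\widehat D$. A component is \emph{visible} if its coefficient is non-zero for at least one $j$. A component of $D$ has the same coefficient in $X$ as its proper transform has in $\widehat X$, so we use the same word for both. The coefficient of $\Ct$ in $[A_j]$ is $(h\cdot A_j)/d$. It is positive, because $A_j$ must meet $D$. We set:
\begin{itemize}
\item $B_0$ and $I$, the unions of the visible and of the invisible components of $\widehat D$;
\item $n=A\cdot B_0$, the number of intersections of $A$ with \emph{visible} components;
\item $\Lambda$, the sum of the $\ell_i$ for which $E_i$ is visible.
\end{itemize}
For suitable positive integers $a_j$ we have a relation $\sum_ja_j[A_j]=\sum_vm_v[\widehat D_v]$ with integers $m_v$ that are non-zero exactly on the visible components, and with $m_{\widehat C}>0$. This makes $B=B_0\cup A$ a balanced divisor, in which $A_j$ has multiplicity $-a_j$. Its space of relations has dimension $k$.

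\begin{lemma}\label{l:upper}
We have $\Phi(B)\le6\big(2g+n-k+b_0(I)\big)$.
\end{lemma}

\begin{proof}
The complement of $\widehat D$ is $\cptwo\setminus C$, and it has Euler characteristic $1+2g$. Let $|I|$ be the number of spheres in $I$. Since $I$ is a forest of spheres, $\chi(I)=|I|+b_0(I)$. Hence
\begin{align*}
\chi(\widehat X\setminus B)&=\chi(\widehat X\setminus\widehat D)-\chi(A\setminus\widehat D)+\chi(I\setminus B)\\
&=(1+2g)-(2k-n-A\cdot I)+\big(|I|+b_0(I)-A\cdot I-B_0\cdot I\big).
\end{align*}
Pairing the relation with an invisible component shows that if it meets $A$ then it also meets $B_0$. So at least $|I|-B_0\cdot I$ invisible components are disjoint from $B$. They form a negative definite forest, and we conclude by Proposition~\ref{p:signature}.
\end{proof}

We now give two lower bounds for $\Phi(B)$. The first is rough, but it detects the tangencies $\ell_i$.

\begin{prop}\label{p:tangency}
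For any union of disjoint test spheres, $\Lambda\le18N+10g+7n+2\ell_c$.
\end{prop}

\begin{proof}
We estimate the terms of \eqref{e:Phi}, starting with the numbers $K\cdot B_v-1$.
\begin{itemize}
\item The curve $\widehat C$ contributes $K\cdot\Ct+\sum_i\ell_i-1$.
\item The new chain over the $i^{\rm th}$ cusp contributes at least $-\ell_i-1$.
\item Each visible $E_i$ contributes $\ell_i-2$.
\item Each of the other $N-c$ exceptional curves contributes at least $-1$.
\item Each $A_j$ contributes at least $-3$.
\end{itemize}
The total is at least $K\cdot\Ct+\Lambda-3N-3k-1$.

Every connected component of $B$ supports a non-zero divisor that is orthogonal to all of its components. It is therefore not negative definite, and it contains $\widehat C$ or some $A_j$. So $\chi(\Delta_B)\le k+1$.

The interior curves of the new chains have square $-2$ and miss $A$, so $m_v$ is an affine function along each chain. Hence each chain contains at most one double point of negative weight, and its invisible part is connected. The tree $\widehat D$ has $N+c$ double points that are not internal to a chain. It follows that $w(B)\ge-(N+2c+n)\ge-3N-n$, and that $b_0(I)\le N+c\le2N$. Together with Lemma~\ref{l:upper}, these estimates give
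\[
K\cdot\Ct+\Lambda+4g+8-6N-6k-n\le\Phi(B)\le12g+6n-6k+12N .
\]
The claim follows from the lower bound on $K\cdot\Ct$ in Lemma~\ref{l:selfint}.
\end{proof}

The second bound has no error term in $N$.

\begin{prop}\label{p:count}
Let $A$ be a single test sphere, and suppose that it meets $\nu$ components of $Q$. Then
\[
c\le72g+43(n+\nu)+2 .
\]
\end{prop}

Theorem~\ref{thm:sphere} follows, since $n$ and $\nu$ are both at most $A\cdot D$.

\begin{proof}
Call a cusp \emph{untouched} if $A$ misses all exceptional curves over it. Let $c'\ge c-\nu$ be the number of untouched cusps. We may assume that $c'\ge3$.

\smallskip
\emph{Step 1: the signs of the multiplicities.}
The divisor $\sum m_v\widehat D_v$ pairs non-negatively with every component of $\widehat D$, and it pairs to zero with those that miss $A$. The components with $m_v>0$ form a connected subtree containing $\widehat C$. Indeed, on any other connected component of $\{m_v>0\}$, the restricted divisor would pair non-negatively with its own components, contradicting the negativity lemma.

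Call the connected components of the rest of the tree \emph{branches}. Each branch is attached to the positive subtree at a single component, its \emph{root}. Each branch meets $A$. Otherwise, the restricted divisor would pair non-positively with the components of the branch, and negatively with the root, so its coefficients would be positive. Hence there are at most $\nu$ branches, and all components over untouched cusps have $m_v>0$.

If a component of a branch other than the root has $m_v=0$, then the multiplicities of its neighbors are non-positive and have non-negative sum, so they vanish too. Thus the invisible part of each branch is connected. We conclude that
\begin{itemize}
\item $b_0(I)\le\nu$;
\item at most $n+\nu$ double points of $B$ have negative weight;
\item all multiplicities are negative on any connected component of $B$ that does not contain $\widehat C$.
\end{itemize}

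\emph{Step 2: an effective adjoint class.}
For an untouched cusp, let $W_i$ and $W_i'$ be the two exceptional curves that meet $V_i$, and let $G_i=\widehat C+2V_i+W_i+W_i'$. By adjunction, $G_i\cdot(K+G_i)=2g\ge0$. Since $-G_i$ is not effective, Theorem~\ref{thm:SW} shows that $K+G_i$ is effective. Averaging over the untouched cusps, $K+G$ is effective, where
\[
G=\widehat C+\frac1{c'}\sum_{i\text{ untouched}}(2V_i+W_i+W_i') .
\]
Here, and after each blow-down below, we use a tame almost complex structure for which $B$ is holomorphic. The blow-downs will not affect the curves over the untouched cusps, so this step remains valid throughout.

Let $\beta_v=B_v\cdot(B-B_v)$ be the valence of $B_v$. Suppose that $B'$ is a connected component of $B$ that does not contain $\widehat C$. The effective divisor $F=\sum_{B_v\subset B'}|m_v|B_v$ is orthogonal to all components of $B$, so it is nef. Therefore
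\begin{equation}\label{e:othercomp}
\sum_{B_v\subset B'}|m_v|(\beta_v-2)=(K+B)\cdot F=(K+G)\cdot F\ge0 .
\end{equation}
In particular, $B'$ is not a linear chain.

\smallskip
\emph{Step 3: a minimal model.}
A \emph{twig} of $B$ is a maximal chain $T_1,\dots,T_s$ of components in which $T_1$ has valence $1$ and the others have valence $2$. By Step~2, every twig is attached, at $T_s$, to a component of valence at least $3$. The curves $\widehat C$ and $V_i$, for $i$ untouched, have valence at least $3$, so they are not in twigs.

We repeatedly blow down symplectic exceptional spheres that either are disjoint from $B$ or are components of twigs (see~\cite[Section~2.1]{LiNing} for these operations). The image of $B$ is again balanced, with the same multiplicities on the remaining components, and its space of relations is still one-dimensional. Each blow-down preserves $\Phi$:
\begin{itemize}
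\item For a sphere disjoint from $B$, the number $(K+B)^2$ increases by one and the Euler characteristic decreases by one.
\item For a component of valence $1$, the number $(K+B)^2$ increases by one and a double point of weight $1$ disappears.
\item A component of valence $2$ has multiplicity $m+m'$, where $m$ and $m'$ are the multiplicities of its neighbors. Then $w(B)$ is unchanged, since $\frac1{m(m+m')}+\frac1{m'(m+m')}=\frac1{mm'}$, and so are the other two terms.
\end{itemize}
The process terminates, and we call the resulting pair $(M,B)$. Every double point of $B$ that does not lie on a twig was already present in $\widehat X$.

A component $T$ of a twig has $T^2\le-2$. This is clear if $T$ lies over an untouched cusp. Otherwise $G\cdot T\le1$, and if $T^2\ge0$ then $T$ would be nef, with $(K+G)\cdot T\le-2-T^2+1<0$.

\smallskip
\emph{Step 4: peeling.}
For a chain, let $\delta(\cdot)$ be the absolute value of the determinant of its intersection matrix. For a twig $T=T_1+\dots+T_s$, put $\alpha_j=\delta(T_1+\dots+T_{j-1})$ and $b_j=\delta(T_{j+1}+\dots+T_s)/\delta(T)$. The entries of the inverse of minus its intersection matrix are $\alpha_ib_j$, for $i\le j$. Let $\Bk$ be the sum over all twigs of $\sum_jb_jT_j$, and set
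\[
P=K+B-\Bk .
\]
Then $P$ is orthogonal to all twigs. We have $0<b_j<1$ and $b_s=1/\delta(T)\le\frac12$. Hence $B-\Bk\ge G$, and $P$ is effective.

We claim that $P$ is nef. For a component $B_v$ that is not in a twig,
\[
P\cdot B_v=2g_v-2+\beta_v-\sum_{T\text{ attached to }B_v}\frac1{\delta(T)} .
\]
This is non-negative, except possibly when $\beta_v=3$ and three twigs are attached. In that case $B_v$ and its twigs form a connected component of $B$ that does not contain $\widehat C$. Then $|m_v|\,P\cdot B_v=P\cdot F\ge0$ by \eqref{e:othercomp}.

Now let $\Gamma\not\subset B$ be a curve with $P\cdot\Gamma<0$. Then $\Gamma^2<0$, because $P$ is effective, and $K\cdot\Gamma<0$. So $\Gamma$ is an exceptional sphere, and $(B-\Bk)\cdot\Gamma<1$. In particular $\Gamma$ meets $B$ only along twigs. We have $B\cdot\Gamma\ne0$ by Step~3, and $B\cdot\Gamma\ne1$ because $B$ is balanced. Thus $\Bk\cdot\Gamma>B\cdot\Gamma-1\ge1$. Add to $\Gamma$ the effective divisor, supported on twigs, that makes the sum $\Gamma^*$ orthogonal to all twigs. Since $\alpha_jb_j\ge b_j$, we have
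\[
\Gamma^*\cdot\Gamma\ge-1+\Bk\cdot\Gamma>0 .
\]
So $\Gamma^*$ is nef, but $P\cdot\Gamma^*=P\cdot\Gamma<0$. This contradicts the effectivity of $P$, and proves the claim.

\smallskip
\emph{Step 5: conclusion.}
For an untouched cusp we have $P\cdot V_i\ge\frac16$. Indeed, at most two twigs are attached to $V_i$. If there are two, then together with $V_i$ they form the whole exceptional divisor over the cusp. This divisor is unimodular, so the two determinants are coprime, and $P\cdot V_i\ge1-\frac12-\frac13$. Therefore
\[
P^2=P\cdot(K+G)+P\cdot(B-\Bk-G)\ge c'\Big(1-\frac2{c'}\Big)\frac16=\frac{c'-2}6 .
\]

Along a twig and at its attaching component, the relation forces the multiplicities to be proportional to $\alpha_1,\dots,\alpha_s,\alpha_{s+1}=\delta(T)$. Consecutive terms are coprime, so the weights of the double points on the twig add up to $\sum_j1/(\alpha_j\alpha_{j+1})=b_1$. On the other hand, $(K+B)^2=P^2+\Bk^2$, and each twig contributes $-b_1$ to $\Bk^2$. These terms cancel in $\Phi(B)$. We have $\chi(M\setminus B)\ge0$ by Proposition~\ref{p:signature}, and the remaining weights add up to at least $-(n+\nu)$ by Step~1. With Lemma~\ref{l:upper}, we obtain
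\[
\frac{c'-2}6-(n+\nu)\le\Phi(B)\le6(2g+n+\nu).
\]
Since $c\le c'+\nu$, the proposition follows.
\end{proof}

\section{Finding test spheres}\label{s:finding}

The following proposition plays the role of the minimal model program for $K+\Theta$. All the contractions in its proof take place in homology, so the almost complex structure on $X$ stays fixed.

\begin{prop}\label{p:mmp}
Suppose that $N\ge3$, and let $\Theta=\sum\theta_vD_v$, with $0<\theta_v\le\frac13$ for every component of $D$. There is a set $\Sc$ of curves in $X$, with negative definite intersection matrix, that has the following properties. Write $\Theta=\Theta_\Sc+\Theta^\circ$, where $\Theta_\Sc$ is the part supported on $\Sc$, and let $\beta$ be the largest coefficient of $\Theta_\Sc$ (or zero if there is none).
\begin{enumerate}[label=(\alph*)]
\item Distinct curves in $\Sc$ have intersection number at most $1$, and $\Theta^\circ\cdot\Gamma<\frac43$ for every $\Gamma\in\Sc$. The curves in $\Sc$ that are not components of $D$ are disjoint exceptional spheres, each with $\Theta\cdot\Gamma<2$.
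\item One of the following holds.
\begin{enumerate}[label=(\roman*)]
\item There are $q\le|\Sc|$ classes $f_l$ in the integral span of $\Sc$, with $f_l^2=K\cdot f_l=-1$, with $0\le\Theta^\circ\cdot f_l<\frac43$ and with $-\beta\le\Theta_\Sc\cdot f_l\le2\beta$, such that
\begin{equation}\label{e:nefcase}
N-9\le2K\cdot\Theta+\Theta^2+\sum_{l=1}^q(1-\Theta\cdot f_l)^2+2\beta^2(|\Sc|-q).
\end{equation}
\item We have $|\Sc|\ge N-1$, and there is a test sphere $F$ with $\Theta\cdot F<2$.
\item We have $|\Sc|\ge N$, and $(K+\Theta)\cdot y<0$ for every non-zero nef class $y$ orthogonal to $\Sc$.
\end{enumerate}
\item The span of $\Sc$ has codimension at most $\max(2,\;10+2K\cdot\Theta+\Theta^2+3\beta N)$ in $H_2(X;\Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
The classes of the symplectic forms that tame $J$ form an open set. Choose such a class $\omega$ outside the countably many proper subspaces spanned by $K+\Theta$ and integral classes. Let
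\[
t_0=\inf\{t\ge0 : K+\Theta+t\omega\text{ is big}\}.
\]
For $t>t_0$, consider the Zariski decomposition $K+\Theta+t\omega=P_t+R_t$. Since $\omega$ is nef, the minimality of $R_t$ shows that $R_t$ grows as $t$ decreases. Its support has at most $N$ curves, so it is a constant set $\Sc$ for $t$ close to $t_0$. For such $t$, the class $P_t$ is the orthogonal projection of $K+\Theta+t\omega$ to $\Sc^\perp$. In the limit we get
\[
K+\Theta+t_0\omega=P+R,
\]
where $P$ is nef and orthogonal to $\Sc$, and $R$ is a positive combination of all curves in $\Sc$.

Put $L=\Theta^\circ+t_0\omega$, and write $R-\Theta_\Sc=\sum_{\Gamma\in\Sc}a_\Gamma\Gamma=:a$. Then $a_\Gamma>-\frac13$, and for every $\Gamma\in\Sc$ we have
\begin{equation}\label{e:discrepancy}
L\cdot\Gamma\ge0,\qquad(K+L)\cdot\Gamma=a\cdot\Gamma .
\end{equation}

\emph{The structure of $\Sc$.}
Suppose that some $f\in\Sc$ has $f^2=K\cdot f=-1$. We contract it formally: we discard $f$, and project $K$, $L$, $a$ and the other classes in $\Sc$ to $f^\perp$. If $\Gamma\cdot f=\mu$, then $\Gamma^2+K\cdot\Gamma$ increases by $\mu(\mu-1)$. The new classes again have negative definite intersection matrix with non-negative off-diagonal entries. They satisfy $\Gamma^2+K\cdot\Gamma\ge-2$ and \eqref{e:discrepancy}. We repeat this as long as possible, in any order. Let $f_1,\dots,f_q\in H_2(X;\Z)$ be the classes that are contracted. They are pairwise orthogonal, and they are non-negative combinations of curves in $\Sc$.

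The remaining classes have $K\cdot\Gamma\ge0$. By \eqref{e:discrepancy} and the negativity lemma, the remaining coefficients $a_\Gamma$ are non-positive. So
\[
K\cdot\Gamma\le a\cdot\Gamma\le a_\Gamma\Gamma^2<-\tfrac13\Gamma^2\le\tfrac13(K\cdot\Gamma+2).
\]
Hence $K\cdot\Gamma=0$ and $\Gamma^2=-2$, and the remaining classes form a union of ADE diagrams.

We now undo the contractions one at a time. Since $\Gamma^2+K\cdot\Gamma$ equals $-2$ at the end, all the numbers $\mu$ are $0$ or $1$. By induction, the intersection graph is at each stage a forest with simple edges. The classes that meet a contracted class intersect pairwise after the contraction, so there are at most two of them. This shows that distinct curves in $\Sc$ have intersection number at most $1$, and that $-\beta\le\Theta_\Sc\cdot f_l\le2\beta$.

Consider a connected component of $\Sc$. If it is contracted entirely, let $Z$ be the last of its classes $f_l$. Otherwise let $Z$ be the highest root of the resulting ADE diagram, viewed in $H_2(X;\Z)$. The pair $(K\cdot Z,Z^2)$ is $(-1,-1)$ or $(0,-2)$. The divisor $Z$ pairs non-positively with every curve of the component. It dominates each of these curves, and each class $f_l$ supported on them. By \eqref{e:discrepancy},
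\[
L\cdot Z=a\cdot Z-K\cdot Z<\tfrac13\sum_{\Gamma\in\Sc}|\Gamma\cdot Z|-K\cdot Z\le-\tfrac13Z^2-K\cdot Z\le\tfrac43 .
\]
This gives the bounds on $\Theta^\circ\cdot\Gamma$ and $\Theta^\circ\cdot f_l$.

A curve in $\Sc$ that is not a component of $D$ is an exceptional sphere, because $J$ is generic. Two such spheres are disjoint, by negative definiteness. Such a sphere can be contracted first, so it meets at most two other curves of $\Sc$, and $\Theta\cdot\Gamma<\frac43+\frac23$. This proves (a).

\smallskip
\emph{The case $t_0=0$.}
We use primes for the projections to the orthogonal complement of $f_1,\dots,f_q$. We have
\[
(K'+\Theta')^2=9-N+2K\cdot\Theta+\Theta^2+\sum_l(1-\Theta\cdot f_l)^2 .
\]
Moreover $P=K'+\Theta'-R'$, where $R'$ is a combination of the $|\Sc|-q$ remaining $(-2)$-classes. Its coefficients lie in $(0,\beta]$, because $a_\Gamma\le0$. Each of these classes pairs with $K'+\Theta'$ to at least $-2\beta$. Hence
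\[
0\le P^2=(K'+\Theta')^2-(K'+\Theta')\cdot R'\le(K'+\Theta')^2+2\beta^2(|\Sc|-q),
\]
and (i) holds.

\smallskip
\emph{The case $t_0>0$.}
Here $P^2=0$, since otherwise $K+\Theta+t_0\omega$ would be big, and bigness is an open condition. If $P=0$, then $\omega$ lies in the span of $K+\Theta$ and $\Sc$. By the choice of $\omega$, this span is the whole space, and (iii) holds. If $P\ne0$, then $K\cdot P=-(\Theta+t_0\omega)\cdot P<0$. By Lemma~\ref{l:fiber}, $P$ is a positive multiple of an embedded sphere $F$ of square zero, which we perturb to a test sphere. As before, $K+\Theta$, $F$ and $\Sc$ span the whole space, so $|\Sc|\ge N-1$. Finally, $(K+\Theta+t_0\omega)\cdot F=0$ gives $\Theta\cdot F<2$. So (ii) holds.

\smallskip
It remains to prove (c), which is clear in cases (ii) and (iii). In case (i) we have $-\beta\le\Theta\cdot f_l<2$, so $(1-\Theta\cdot f_l)^2\le1+3\beta$. As $2\beta^2\le3\beta$ and $q\le|\Sc|\le N$, inequality \eqref{e:nefcase} gives $N+1-|\Sc|\le10+2K\cdot\Theta+\Theta^2+3\beta N$.
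\end{proof}

\section{Bounds on the number of cusps}\label{s:proof}

We now prove Theorem~\ref{thm:main} with $\kappa=r^2$, where $r=10^9$. Suppose for a contradiction that $c>200g+r^2$. Then
\[
N\ge c>r^2\qquad\text{and}\qquad g<c/200\le N/200 .
\]
We first show that fewer than $r$ cusps can have $\ell_i$ comparable to $N$. If there were more, Proposition~\ref{p:mmp} would produce so many test spheres that many of the corresponding $E_i$ would be visible.

\begin{lemma}\label{l:few}
Under these assumptions, $\ell_r\le N/10^4$.
\end{lemma}

\begin{proof}
Suppose that $\ell_r>N/10^4$, and set $\theta=100/\ell_r$. Then $\theta N<10^6$, and in particular $\theta\le\frac13$. Define $\Theta$ by giving each $E_i$ the coefficient $\min(\theta,100r/\ell_i)$, and every other component of $D$ the coefficient $\theta$. Let $\Theta_Q=\Theta-\theta\Ct$.

By Lemma~\ref{l:selfint} and \eqref{e:KQ}, we have
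\[
2K\cdot\Theta\le2\theta(2N+6g)\le5\theta N,\qquad\theta^2\Ct^2\le\theta^2(2\ell_r+4g+5)\le\theta N .
\]
The curve $E_i$ contributes at most $100r$ to $\Ct\cdot\Theta_Q$ if $i\le r$, and at most $100$ if $i>r$. Hence $\Ct\cdot\Theta_Q\le100r^2+100c+\theta c\le201N$. Since $\Theta_Q^2\le0$, we get $\Theta^2\le403\,\theta N$. Let $\Sc$ be given by Proposition~\ref{p:mmp}. By part (c), its span has codimension at most $10+411\,\theta N$, which is less than $r/2$.

None of $E_1,\dots,E_r$ belongs to $\Sc$, by part (a). Indeed, if $\Ct\in\Sc$ this is because $\Ct\cdot E_i\ge2$, and if $\Ct\notin\Sc$ it is because $\theta\,\Ct\cdot E_i\ge100$. Consider the surjection $H_2(X;\Q)\to\Q^r$ that records the coefficients of $E_1,\dots,E_r$ in the basis given by $D$. It kills every component of $D$ that lies in $\Sc$, and it maps the span of $\Sc$ onto a subspace of dimension greater than $r/2$. Choose exceptional spheres $A_1,\dots,A_k\in\Sc$, not contained in $D$, whose images form a basis of this subspace. Then $k\le r$, and we perturb the $A_j$ to disjoint test spheres. At least $r/2$ of the curves $E_1,\dots,E_r$ are visible for this collection, so
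\[
\Lambda\ge r\ell_r/2>5\cdot10^4\,N .
\]

Every visible component has coefficient at least $\min(\theta,100r/\Lambda)$ in $\Theta$, and $\Theta\cdot A_j<2$. Therefore
\[
n\le r\Big(\frac{\ell_r}{50}+\frac{\Lambda}{50r}\Big)\le\frac{3\Lambda}{50}.
\]
Also $2\ell_c\le2\ell_r\le4\Lambda/r$. Proposition~\ref{p:tangency} now gives $\Lambda\le19N+\Lambda/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the assumptions above, and we define a new divisor $\Theta$. Its coefficient is $\frac13$ on $\Ct$ and $w_i$ on $E_i$, where
\[
w_i=\min\Big(\frac1{100},\frac{N}{10r\ell_i}\Big)\quad\text{for }i\le r,\qquad w_i=\frac{1000}{c}\quad\text{for }i>r .
\]
On all other components of $Q$ the coefficient is $\frac1{100}$. Using Lemma~\ref{l:few} for the terms with $i>r$, we have
\begin{equation}\label{e:weights}
1000\le\sum_iw_i\ell_i\le\frac N5 .
\end{equation}

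\emph{There is a test sphere $A$ with $\Theta\cdot A<2$.}
Let $\Sc$ be given by Proposition~\ref{p:mmp}. If $\Sc$ contains a curve that is not a component of $D$, or if we are in case (ii), we are done. So suppose that $\Sc$ consists of components of $D$. If $\Ct$ were in $\Sc$, then no $E_i$ would be, and $\Theta^\circ\cdot\Ct\ge1000$ by \eqref{e:weights}, contradicting part (a). Hence $\Sc$ consists of components of $Q$, and $\beta\le\frac1{100}$.

In case (iii) we have $(K+\Theta)\cdot h=\frac d3-3<0$. Then $d\le8$, and the genus formula gives $c\le21$, which is false.

In case (i), each $f_l$ is orthogonal to $h$ and satisfies $f_l^2=K\cdot f_l=-1$. So it is one of $e_1,\dots,e_N$, and $\Ct\cdot f_l\ge2$. It follows that $\frac23-\frac1{100}\le\Theta\cdot f_l<\frac43+\frac2{100}$. Hence the last two terms of \eqref{e:nefcase} add up to at most $(\frac13+\frac1{50})^2N\le\frac N8$. The component $\Ct$ contributes
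\[
\tfrac23K\cdot\Ct+\tfrac19\Ct^2=\tfrac59K\cdot\Ct+\tfrac19(2g-2)\le\tfrac59N+4g
\]
to $2K\cdot\Theta+\Theta^2$, by Lemma~\ref{l:selfint}. By \eqref{e:KQ} and \eqref{e:weights}, the terms involving $Q$ contribute at most $\frac2{100}N+\frac23(\frac N5+\frac c{100})\le0.16\,N$. Thus \eqref{e:nefcase} gives
\[
N-9\le\Big(\frac59+0.16+\frac18\Big)N+4g<0.87\,N ,
\]
which is false as well. This proves that $A$ exists.

\smallskip
\emph{The sphere $A$ has few visible intersections.}
Let $n'$ be the number of intersections of $A$ with the components of $D$ other than $E_1,\dots,E_r$. These components have coefficient at least $1000/c$ in $\Theta$, so $n'\le c/500$. Let $n''$ be the number of intersections of $A$ with the visible curves among $E_1,\dots,E_r$. Then $n\le n'+n''$ and $\nu\le n'+r$.

A visible $E_i$ has $\ell_i\le\Lambda$, so the definition of $w_i$ gives $n''\le200+20r\Lambda/N$. Proposition~\ref{p:tangency} and Lemma~\ref{l:few} give $\Lambda\le19N+7n''$. Since $N>r^2$, these two inequalities imply that $n''\le400r$. Proposition~\ref{p:count} now yields
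\[
c\le72g+43\Big(\frac c{250}+401r\Big)+2\le0.54\,c+2\cdot10^4\,r .
\]
This contradicts $c>r^2$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fill}]
Gluing a rational homology ball filling to the concave neighborhood of $C$ gives a closed symplectic manifold that contains $C$ and has the rational homology of $\cptwo$. By~\cite[Theorem~1.4]{bigGS}, such a manifold is symplectomorphic to $\cptwo$, up to scale. Theorem~\ref{thm:main} then shows that $C$ has at most $\kappa$ cusps.
\end{proof}

\section{Further speculations and questions}\label{s:questions}

\subsection{The optimal bound}
The size of $\kappa$ comes mostly from Lemma~\ref{l:few}, where the estimates are crude. There is also a loss that is inherent in the method: Proposition~\ref{p:signature} is an inequality of the form $\sigma\le\chi$, while the Bogomolov--Miyaoka--Yau inequality has the form $3\sigma\le\chi$.

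\begin{question}
Does every symplectic rational cuspidal curve in $\cptwo$ have at most four cusps?
\end{question}

By~\cite{KorasPalka}, a curve with five or more cusps would not be equisingularly isotopic to a complex curve.

\subsection{A logarithmic inequality}
For a complex rational cuspidal curve, $(K+\widehat D)^2$ is bounded above by a universal constant. Lemma~\ref{l:upper} only controls the contribution of the visible components to this number.

\begin{question}
Is $(K+\widehat D)^2$ bounded above in terms of $g$ alone, for all symplectic cuspidal curves in $\cptwo$?
\end{question}

\subsection{Reducible singularities}
In the proof of Lemma~\ref{l:selfint} it is essential that the links of the singularities are knots. A version of that lemma for algebraic links would be the first step toward the following.

\begin{question}
Is the number of singular points of an arbitrary irreducible symplectic curve $C\subset\cptwo$ bounded in terms of $b_1(C)$?
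\end{question}

\end{document}
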